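# Static vacuum extensions near the horizon: existence, unbounded multiplicity and non-existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bartnik's static extension problem near the boundary data of the Schwarzschild horizon. For symmetric data, every nondegenerate solution of the scalar equation $-\Delta v+v+b^2/v=h$ on $S^2$ produces a static vacuum extension. It follows that for every $N$ there are nearly round data, with positive Gauss curvature and constant positive mean curvature, that have at least $N$ non-isometric extensions. All of them are strictly outer-minimizing and free of horizons, and none realizes the Bartnik mass. We also prove a quantitative non-existence theorem without symmetry assumptions.

## 1. Introduction

A *static extension* of Bartnik data $(\gamma,H)$ on $\Sigma=S^2$ is an asymptotically flat metric $g$ on $M\cong\mathbb R^3\setminus B$, together with a function $u>0$ tending to $1$ at infinity, such that
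$$u\,\mathrm{Ric}_g=\nabla^2u,\qquad \Delta_gu=0.$$
Both $g$ and $u$ are smooth up to $\Sigma=\partial M$. The boundary has induced metric $\gamma$ and mean curvature $H$ with respect to the normal $\nu$ pointing into $M$. Bartnik [B] conjectured that the extension exists and is unique when $H>0$. We write $\gamma_0$ for the unit round metric.

### Known results

Anderson and Khuri [AK] showed that the boundary map $(g,u)\mapsto(\gamma,H)$ is Fredholm of index zero. Their existence theorem states that, on a component of the space of strictly outer-minimizing solutions, this map has degree one mod 2 over an implicitly defined set of data. They compute the degree by arguing that extensions are unique near the horizon data $(\gamma_0,0)$.

*Existence.* Existence and local uniqueness hold near the Euclidean round sphere [Mi, A1], near the boundary of any Euclidean exterior region [AH1, AH3], near generic boundaries in static backgrounds [AH2], and near each Schwarzschild sphere outside the horizon [AAEH, E]. These results perturb a fixed solution with $u>0$. Anderson [A2] gives an existence statement up to an undetermined constant factor in $H$.

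*Non-existence.* Mass minimizers need not exist [AJ]. Anderson [A3, Theorem 1.1] shows that there is no static extension if the Gauss curvature of $\gamma$ is a Morse function and $H>0$ is sufficiently small.

*Non-uniqueness.* The preprint [AK2] deduces non-uniqueness from a surjectivity statement that is absent from the final version of [AK]. One of its two extensions is not outer-minimizing. In [A3], local non-uniqueness is described as expected. I know of no earlier unconditional proof of non-uniqueness.

### New results

Call a function on $S^2$ *symmetric* if it depends only on the polar angle $\vartheta$ and is invariant under reflection in the equator. Let $b$ and $h>0$ be smooth and symmetric, with $b=0$ at the poles. For small $\varepsilon>0$ put $L=\log(1/\varepsilon)$ and
$$\gamma_\varepsilon=e^{-2\varepsilon Lb}d\vartheta^2+e^{2\varepsilon Lb}\sin^2\vartheta\,d\varphi^2,\qquad H_\varepsilon=\varepsilon h.\tag{1.1}$$
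The metric $\gamma_\varepsilon$ is smooth and has area $4\pi$. On the round sphere consider the equation
$$-\Delta v+v+\frac{b^2}{v}=h.\tag{1.2}$$
A positive symmetric solution $v_*$ is *nondegenerate* if $\mathcal M=-\Delta+1-b^2/v_*^2$ is injective on symmetric functions.

**Theorem 1 (existence).** *Let $v_*$ be a nondegenerate positive symmetric solution of (1.2). For all small $\varepsilon$, the data (1.1) have a static extension with the following properties as $\varepsilon\to0$.*

*(a) Uniformly on $\Sigma$, we have $2u/\varepsilon\to v_*$, the principal curvatures tend to $\pm b/v_*$, and $\varepsilon\,\mathrm{Ric}(e_\varphi,e_\varphi)\to-b/v_*^2$. Here $e_\varphi$ is the unit vector along $\partial_\varphi$.*

*(b) The ADM mass is*
$$m=\frac12+\frac{\varepsilon^2L}{8}\Big(\int_0^\pi b^2\sin\vartheta\,d\vartheta+o(1)\Big).$$

*(c) If $h>b^2(1/v_*-1/\max v_*)$, then $M$ is foliated by strictly mean-convex spheres, $\Sigma$ is strictly outer-minimizing, and $M$ contains no closed minimal surface.*

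For example, let $h=1$ and $\sup|b|<\frac12$. The constants $\frac12$ and $1$ are a subsolution and a supersolution of (1.2). The symmetric solution between them is nondegenerate and satisfies the hypothesis of (c). Thus outer-minimizing extensions exist for deviations from roundness of size $H\log(1/H)$.

**Theorem 2 (unbounded multiplicity).** *For every $N$, every $C^\infty$ neighbourhood of $(\gamma_0,0)$ contains real-analytic data $(\gamma,H)$ such that:*

1. *$K_\gamma>0$, $H$ is a positive constant, and the data bound a 3-ball of positive sectional curvature;*
2. *there are $N$ pairwise non-isometric static extensions, each with strictly outer-minimizing boundary and no closed minimal surface;*
3. *each of these $N$ extensions has mass strictly greater than the Bartnik mass of $(\gamma,H)$.*

Let $\lambda_D(\gamma)$ be the least absolute value of an eigenvalue of the Dirac operator of $\gamma$. By Bär's theorem [Bä], if $\gamma$ has area $4\pi$ then $\lambda_D(\gamma)\ge1$, with equality only for round metrics.

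**Theorem 3 (non-existence).** *Let $\gamma$ be any metric on $S^2$ of area $4\pi$ for which $-\Delta_\gamma+K_\gamma$ is positive definite. There is a constant $C(\gamma)$ such that, whenever $(\gamma,H)$ has a static extension,*
$$\lambda_D(\gamma)-1\le C(\gamma)\sup|H|.$$
*In particular, if $\gamma$ is not round, there is no extension when $\sup|H|$ is small.*

Under its spectral hypothesis, Theorem 3 removes the Morse condition of [A3], which excludes every symmetric metric. It also allows $H$ of either sign.

**Relation to [AK].** Every neighbourhood of the point where the degree in [AK] is computed contains data with no extension, and data with arbitrarily many outer-minimizing ones. Theorem 1(a),(c) also shows that the curvature bound of [AK, Theorem 4.1] cannot be uniform as $H\to0$, contrary to [AK, Remark 4.4]. This does not contradict the statements of [AK, Theorems 1.2 and 1.3], and we do not use them.

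## 2. The equations

Let $A$ be the second fundamental form of $\Sigma$, let $K=K_\gamma$, and let $p=\partial_\nu u$. For a static vacuum metric the Gauss and Codazzi equations read
$$\Delta_\gamma u+Hp=u(K-\det A),\qquad \operatorname{div}_\gamma(uA)=dp+u\,dH.\tag{2.1}$$

We use Weyl's axisymmetric solutions [W]; see [CRS] for a numerical study of Bartnik's problem in this class. In Sections 2–5, $u$ may tend to any positive constant at infinity. On $[0,\infty)\times S^2$, with coordinates $(t,\theta,\varphi)$, write
$$g=e^{2\sigma}(dt^2+d\theta^2)+f^2d\varphi^2,\quad f=e^W\sin\theta,\quad u=e^U=Re^{-W},\quad \rho=uf=R\sin\theta.$$
A prime denotes $\partial_\theta$, and $\Delta_0=\partial_t^2+\partial_\theta^2$. In these sections $\nabla$ and $\operatorname{Div}$ refer to the product metric $dt^2+\gamma_0$, so that $\operatorname{Div}X=\partial_tX^t+(X^\theta)'+\cot\theta\,X^\theta$.

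Weyl's construction starts from solutions of
$$\Delta_0\rho=0,\qquad \operatorname{Div}(R\nabla U)=0,\qquad d\rho\neq0.\tag{2.2}$$
Define $z$ by $z_t=\rho'$ and $z'=-\rho_t$. Then $U$ is harmonic in the Euclidean cylindrical coordinates $(\rho,z,\varphi)$. The pair $(g,u)$ is static vacuum when
$$e^\sigma=e^{k-U}|\nabla\rho|,\qquad k_\rho=\rho(U_\rho^2-U_z^2),\qquad k_z=2\rho U_\rho U_z.\tag{2.3}$$
It is regular on the axis if $k$ vanishes there.

On $\{t=0\}$ put
$$J=e^{\sigma+W},\qquad q=RW_t/J,\qquad P=p+q=R_t/J.$$
The principal curvatures are $q/u$, in the direction $e_\varphi$, and $H-q/u$. So (2.1) becomes
$$-\Delta_\gamma u+Ku+\frac{q^2}{u}=HP,\qquad P'+2\frac{f'}{f}\Big(q-\frac{uH}2\Big)=Hu'.\tag{2.4}$$
Multiplying these equations by $e^{2\sigma}f$ and $e^\sigma f$ gives the equivalent system
$$\begin{aligned}(e^\sigma H)\rho_t-\sigma'\rho'&=uf_t^2/f-fu''-f'u'-uf'',\\ (e^\sigma H)\rho'+\sigma'\rho_t&=f(\rho_t/f)'+2uf'f_t/f.\end{aligned}\tag{2.5}$$
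Since $d\rho\ne0$, the system (2.5) determines $e^\sigma H$ and $\sigma'$ from $u$ and $f$.

## 3. Linear estimates

All functions of $\theta$ below are $\pi$-periodic. They are either even, $a=\hat a_0/2+\sum_{n>0}\hat a_n\cos n\theta$, or odd, $a=\sum_{n>0}\hat a_n\sin n\theta$ with $\hat a_0=0$. Fourier indices are even integers. Put $\langle n\rangle=1+|n|$ and
$$\|a\|_\tau^2=\tfrac12\hat a_0^2+\sum_{n>0}\langle n\rangle^{2\tau}\hat a_n^2.$$
These are the Sobolev norms $H^\tau$ of the circle. We work at a large integer order $s\ge10$. The reason is that the terms which are singular on the axis then have leading part of norm $O(1/s)$.

**Constants.** $C_0$ denotes a constant depending at most on $\min v_*$ and $\max v_*$. In particular it is independent of $s$. A constant $C$ may depend on $s,b,h,v_*$. Neither depends on $\varepsilon$.

**Lemma 3.1.** *Let $a_n^\sharp=\sum_{l>n}|\hat a_l|$. For $\tau\ge1$ we have $\|a^\sharp\|_\tau\le\tau^{-1}\|a\|_{\tau+1}$. The same holds if a nondecreasing weight is inserted in both norms.*

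*Proof.* The kernel $\langle n\rangle^\tau\langle l\rangle^{-\tau-1}1_{l>n}$ has row and column sums at most $1/\tau$, so Schur's test applies. A nondecreasing weight only decreases the kernel. ∎

For odd $X$, the $n$-th coefficient of $\cot\theta\,X$ is $\hat X_n+2\sum_{l>n}\hat X_l$. Hence
$$\|\cot\theta\,X\|_\tau\le\|X\|_\tau+\tfrac2\tau\|X\|_{\tau+1}.\tag{3.1}$$
For even $a$, let $\mathcal Ta$ be the mean-zero primitive of $\cot\theta\,(a-a(0))$. For $n>0$ its $n$-th coefficient is $n^{-1}(\hat a_n+2\sum_{l>n}\hat a_l)$. Hence
$$\|\mathcal Ta\|_s\le2\|a\|_{s-1}+\tfrac4s\|a\|_s.\tag{3.2}$$

For even $a$, define $r=\mathcal Ea$ by requiring that $r\sin\theta$ be the decaying $\Delta_0$-harmonic function with boundary value $a\sin\theta$. Put $\mathcal Na=-r_t|_{t=0}$.

**Lemma 3.2.** *The $n$-th coefficient of $\mathcal Na$ is $\langle n\rangle\hat a_n+2\sum_{l>n}\hat a_l$. For $\tau\ge1$ and $t\geq 0$,*
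$$e^{t/2}\big(\|r(t)\|_{\tau+1}+\|r_t(t)\|_\tau\big)+\|r\|_{L_t^2H^{\tau+3/2}}+\|r_t\|_{L^2_tH^{\tau+1/2}}\le C_0\|a\|_{\tau+1}.$$

*Proof.* We have $r\sin\theta=\frac12\sum_{n\ge0}(\hat a_n-\hat a_{n+2})e^{-(n+1)t}\sin(n+1)\theta$. Dividing by $\sin\theta$ gives
$$\hat r_n=\hat a_ne^{-(n+1)t}-(1-e^{-2t})\sum_{l>n}\hat a_le^{-(l-1)t}.$$
This yields the formula for $\mathcal N$, and also
$$\langle n\rangle|\hat r_n|+|\partial_t\hat r_n|\le C_0e^{-\langle n\rangle t/2}\big(\langle n\rangle|\hat a_n|+a_n^\sharp\big).$$
Now apply Lemma 3.1. ∎

**Lemma 3.3.** *For $0<\delta<1$ and odd $\xi$, put $\eta=\cot\theta\,\xi$ and $\mathcal L_\delta\xi=\xi'+\eta+\delta\mathcal N\eta$. For each even $F\in H^s$ there is a unique odd $\xi=:\mathcal L_\delta^{-1}F$ with $\xi,\eta\in H^{s+1}$ such that $\mathcal L_\delta\xi-F$ is constant. It satisfies*
$$\|\xi\|_{s+1}+\delta\|\eta\|_{s+1}\le C_0\|F\|_s.$$

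*Proof.* Put $X_n=\hat\xi_n+\delta\hat\eta_n$ for $n>0$. The equation reads $\langle n\rangle X_n+2\sum_{l>n}X_l=\hat F_n$. By Lemma 3.1 and a Neumann series it has a unique solution, and $\|X\|_{s+1}\le2\|F\|_s$.

The relation $\eta=\cot\theta\,\xi$ is equivalent to $\hat\eta_n-\hat\eta_{n+2}=\hat\xi_n+\hat\xi_{n+2}$ for $n\ge0$. For $n>0$ this becomes
$$(1+\delta)\hat\eta_n-(1-\delta)\hat\eta_{n+2}=X_n+X_{n+2}.$$
The shift $(\hat\eta_n)\mapsto(\hat\eta_{n+2})$ has norm at most one. So there is a unique solution $(\hat\eta_n)_{n>0}$ in $H^{s+1}$, of norm at most $\delta^{-1}\|X\|_{s+1}$. Finally $\hat\xi_n=X_n-\delta\hat\eta_n$ and $\hat\eta_0=\hat\eta_2+\hat\xi_2$. ∎

### Weighted energies

Put
$$\omega(t)=\varepsilon+\sinh t,\qquad G(t)=\int_t^\infty\frac{d\tau}{\omega(\tau)}.$$
Then $G(0)=L+O(1)$, and $\int_0^\infty(G+G^2+\omega G^2+\varepsilon^2\omega^{-3})\,dt=O(1)$.

Let $y(t)$ satisfy $\int\omega(y^2+y_t^2)<\infty$. Then
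$$\int\omega y^2\le16\int\omega y_t^2,\qquad \langle n\rangle(1+\varepsilon\langle n\rangle)\int y^2\le2\int\omega\big(y_t^2+\langle n\rangle^2y^2\big).\tag{3.3}$$
The first inequality follows by integrating by parts, since $\omega\le2\omega_t$. The second follows from $\int y^2=-2\int tyy_t$ and $\omega\ge\max(t,\varepsilon)$.

Let $\mu$ be the Fourier multiplier $\mu_n=\langle n\rangle^s(1+\varepsilon\langle n\rangle)^{1/2}$. Write $|a|_\mu=\|\mu a\|_0$, with inner product $\langle\cdot,\cdot\rangle_\mu$. Let $|a|_\pm$ be the norms with weights $\mu_n\langle n\rangle^{\pm1}$. Define
$$E(y)^2=\int_0^\infty\omega\big(|y_t|_\mu^2+|y|_+^2\big)dt.$$
By (3.3),
$$E(y)^2\le C_0\int\omega|\nabla y|_\mu^2,\qquad \Big|\int\langle S,y\rangle_\mu dt\Big|\le2\|S\|_{L_t^2H^{s-1/2}}E(y).\tag{3.4}$$
For $a=a(\theta)$, let $\tilde a$ be the extension with coefficients $\hat a_ne^{-\langle n\rangle t}$. Direct integration gives
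$$E(\tilde a)\le C_0(\|a\|_s+\varepsilon\|a\|_{s+1}).\tag{3.5}$$

For all $n,l\in\mathbb Z$ we have $|\mu_{n+l}-\mu_n|\le C(\langle l\rangle\mu_n/\langle n\rangle+\mu_l)$. Young's inequality therefore gives
$$\|\mu(aX)-a\,\mu X\|_0+|aX|_-\le C|a|_\mu|X|_-.\tag{3.6}$$
In particular $|aX|_\mu\le C|a|_\mu|X|_\mu$.

## 4. Construction of the extension

### 4.1. The unknowns

There are three unknowns: the boundary potential $\varepsilon v$, a reparametrization $\vartheta=\theta+\xi(\theta)$, and a number $\kappa$ that fixes $u$ at infinity. Let $\mathcal K$ be the convex set of triples $(v,\xi,\kappa)$, with $v$ even and $\xi$ odd, such that
$$\|v-v_*\|_{s+1}\le d,\qquad \|\xi\|_{s+1}+\varepsilon\|\cot\theta\,\xi\|_{s+1}\le\Lambda\varepsilon,\qquad|\kappa|\le d^2.$$
Here $d\le1$ is small enough that $v_*/2\le v\le2v_*$.

We will choose first $s$, then $\Lambda$ and $d$, and finally $\varepsilon$. The constants $C_0$ and $C$ do not depend on $\Lambda$ or $d$. All estimates are uniform on $\mathcal K$ and hold for $\varepsilon<\varepsilon_0(s,\Lambda,d)$. The symbols $O$ and $o$ refer to $\varepsilon\to0$ with $s,\Lambda,d$ fixed.

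Given an element of $\mathcal K$, put $\eta=\cot\theta\,\xi$, $\delta=\varepsilon v(0)$, and
$$W_0=\log\frac{\sin\vartheta}{\sin\theta}+\varepsilon Lb(\vartheta),\qquad\sigma_0=\log\vartheta'-\varepsilon Lb(\vartheta),\qquad J=e^{\sigma_0+W_0},$$
$$u_0=\varepsilon v,\qquad R_0=u_0e^{W_0},\qquad H=\varepsilon h(\vartheta).$$
Then $\gamma=e^{2\sigma_0}d\theta^2+e^{2W_0}\sin^2\theta\,d\varphi^2$ and $H$ are the data (1.1), written in the coordinate $\theta$.

We have $\|\eta\|_s\le2\Lambda\varepsilon$ and $\|\eta\|_{s+1}\le\Lambda$. Also $\sin\vartheta/\sin\theta=\cos\xi+\eta\,(\sin\xi)/\xi$ is a smooth function of $(\xi,\eta)$. The standard tame estimates for products and compositions give
$$\begin{gathered}W_0=\eta+\varepsilon Lb(\theta)+e,\qquad\|e\|_s+\varepsilon\|e\|_{s+1}=o(\varepsilon),\\ \|J-1-\xi'-\eta\|_s=o(\varepsilon),\qquad\|R_0-\varepsilon v-\varepsilon v\eta\|_{s+1}=o(\varepsilon).\end{gathered}\tag{4.1}$$

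We claim that $\|(v-v(0))\eta\|_{s+1}=O(\varepsilon)$. In the Leibniz expansion, every term other than $(v-v(0))\eta^{(s+1)}$ is bounded by $C\|\eta\|_s$. For that term, use $|v-v(0)|\le C|\sin\theta|$ and differentiate the identity $\sin\theta\,\eta=\cos\theta\,\xi$. Consequently
$$\|R_0-\varepsilon v-\delta\eta\|_{s+1}=o(\varepsilon),\qquad\|R_0\|_s\le C\varepsilon,\qquad\|R_0\|_{s+1}\le(C_0\Lambda+C)\varepsilon.\tag{4.2}$$

### 4.2. The exterior problem

Set $R=\sinh t+r$ with $r=\mathcal ER_0$. Then $\Delta_0\rho=0$. Lemma 3.2 and (4.2) give
$$|r_t|+|r|_\mu\le C\varepsilon,\qquad\tfrac12\cosh t\le R_t\le2\cosh t,\qquad C_0^{-1}\omega\le R\le C_0\omega.\tag{4.3}$$

The Schwarzschild metric of mass $\frac12$ corresponds to $R=\sinh t$ and $\sigma=W=W_S:=2\log\cosh(t/2)$. We write
$$W=W_S+\psi-\varepsilon L\kappa.$$
Since $\operatorname{Div}\nabla R=R-\cot\theta\,R'$, the second equation in (2.2), with boundary value $W_0$, becomes
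$$\operatorname{Div}(R\nabla\psi)=S:=r-\cot\theta\,r'-\big(r\tanh\tfrac t2\big)_t,\qquad\psi|_{t=0}=W_0+\varepsilon L\kappa.\tag{4.4}$$
By Lemma 3.2, (3.1) and (4.2),
$$\|S\|_{L_t^2H^{s-1/2}}\le(C_0\Lambda+C)\varepsilon,\qquad|S|\le C\varepsilon e^{-t/2}.\tag{4.5}$$
By (3.3) and Lax–Milgram, (4.4) has a unique solution for which $\omega(\psi^2+|\nabla\psi|^2)$ is integrable on $[0,\infty)\times S^2$. It is symmetric. Put
$$Q=R\psi_t|_{t=0},\qquad\beta=b(\theta)+\kappa,\qquad w=\psi-\varepsilon\beta G.$$

**Proposition 4.1.** *If $s$ is large, depending only on $\min v_*$ and $\max v_*$, then*
$$E(w)+\|Q\|_s\le(C_0\Lambda+C)\varepsilon,\qquad\sup|Q+\varepsilon\beta|=O(\varepsilon/L).$$

*Proof.* By approximation in $H^{s+1}$ we may assume that $R_0$ and $W_0$ are smooth. Difference quotients along the rotations of $S^2$ then show that all tangential derivatives of $w$ have finite weighted energy. Hence $E(w)<\infty$.

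The function $w$ solves $\operatorname{Div}(R\nabla w+F)=S$, where
$$F=\varepsilon\beta\,\frac{\varepsilon-r}{\omega}\,\partial_t+\varepsilon RG\beta'\,\partial_\theta,\qquad\int\omega^{-1}|F|_\mu^2dt\le C\varepsilon^2.$$
At $t=0$ we have $Rw_t+F^t=Q+\varepsilon\beta$. By (4.1), the boundary value $w_0$ of $w$ satisfies
$$\|w_0\|_s+\varepsilon\|w_0\|_{s+1}\le(C_0\Lambda+C)\varepsilon.\tag{4.6}$$

*Low-order estimate.* The function $w_0G/G(0)$ has weighted Dirichlet energy $O(\varepsilon^2/L)$. Test the equation against $w-w_0G/G(0)$ on $[0,\infty)\times S^2$, and use (3.3) and the second bound in (4.5). This gives
$$\int\omega\|\nabla w\|_{L^2(S^2)}^2dt\le C\varepsilon^2,$$
with $C$ independent of $\Lambda$. By Ehrling's lemma, for each $\alpha>0$,
$$|X|_-\le2\|X\|_{s-1/2}\le\alpha\|X\|_s+C_\alpha\|X\|_{L^2(S^2)}.$$
Hence
$$\Big(\int\omega|\nabla w|_-^2dt\Big)^{1/2}\le\alpha E(w)+C_\alpha\varepsilon.\tag{4.7}$$

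*High-order estimate.* Pair the equation in $\langle\cdot,\cdot\rangle_\mu$ with an even function $y$ having $E(y)<\infty$ and boundary value $y_0$:
$$-\langle Q+\varepsilon\beta,y_0\rangle_\mu=\int\Big[\langle R\nabla w+F,\nabla y\rangle_\mu-\langle\cot\theta\,(Rw'+F^\theta),y\rangle_\mu+\langle S,y\rangle_\mu\Big]dt.$$
By (3.6) and (4.3),
$$\|\mu(R\nabla w)-R\mu\nabla w\|_0\le C\omega|\nabla w|_-.$$
Using also the weighted form of (3.1),
$$|\cot\theta\,Rw'|_-\le\frac{C_0}s\,\omega|w'|_\mu+C\omega|w'|_-.$$
Now use (3.4), (4.5), and (4.7) with $\alpha$ small depending on $s$. We obtain
$$\Big|\langle Q+\varepsilon\beta,y_0\rangle_\mu+\int(R\mu\nabla w,\mu\nabla y)_0\,dt\Big|\le\Big(\frac{C_0}sE(w)+(C_0\Lambda+C)\varepsilon\Big)E(y).\tag{4.8}$$

Take $y=w-\tilde w_0$, so that $y_0=0$. By (4.3) and (3.4), the bilinear form on the left is bounded and coercive for $E$, with constants independent of $s$. For large $s$ the first term on the right is therefore absorbed. Then (3.5) and (4.6) give the bound on $E(w)$.

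Next take $y=\tilde a$, where $\hat a_n$ is the $n$-th coefficient of $Q+\varepsilon\beta$ divided by $1+\varepsilon\langle n\rangle$. Then (4.8) and (3.5) give the bound on $\|Q\|_s$.

*Asymptotics.* By (4.4),
$$R\psi_t=Q+\int_0^tY,\qquad Y=S-(R\psi')'-\cot\theta\,R\psi',\qquad|Y|\le C\varepsilon e^{-t/2}+C\omega\|\psi\|_3.\tag{4.9}$$
Divide by $R$ and integrate over $t\in(0,\infty)$. We have $\int dt/R=L+O(1)$, because $|1/R-1/\omega|\le C\varepsilon\omega^{-2}$. Also $\int G|Y|\,dt\le C(\varepsilon+E(w))$. Therefore
$$-\psi|_{t=0}=LQ+O(\varepsilon).$$
Since $\psi|_{t=0}=\varepsilon L\beta+O(\varepsilon)$, the proof is complete. ∎

### 4.3. The fixed point

Put $P=(1-\mathcal NR_0)/J$, $q=Q/J$ and $\mathring q=q-u_0H/2$. We measure the errors in the two equations (2.4) by
$$\mathcal G=\varepsilon^{-1}\big(-\Delta_\gamma u_0+K_\gamma u_0+q^2/u_0-HP\big),$$
$$\mathcal C=P+2\mathcal T\mathring q+\int_0^\theta(2W_0'\mathring q-Hu_0').$$
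Indeed, (2.4) holds if $\mathcal G=0$, $\mathcal C$ is constant, and $\mathring q(0)=0$.

By (4.1), (4.2), Proposition 4.1 and interpolation,
$$\|P-1+\mathcal L_\delta\xi\|_s\le C\varepsilon,\qquad\|\mathring q\|_s\le(C_0\Lambda+C)\varepsilon,$$
$$\|q+\varepsilon\beta\|_{s-1}+\|\mathring q+\varepsilon\beta\|_{s-1}=o(\varepsilon).$$
Also $\|W_0\|_s+\|\sigma_0\|_s=o(1)$, and $K_\gamma=K_{\gamma_\varepsilon}\circ\vartheta\to1$ in $H^s$. With (3.2) we obtain
$$\|\mathcal C-1+\mathcal L_\delta\xi\|_s\le(C_0\Lambda/s+C)\varepsilon.\tag{4.10}$$
In $H^{s-1}$ we have $\mathcal G=-\Delta v+v+\beta^2/v-h+o(1)$. Therefore
$$\|\mathcal G-\mathcal M(v-v_*)\|_{s-1}\le Cd^2+o(1).\tag{4.11}$$
Since $b(0)=0$, Proposition 4.1 also gives
$$\kappa+\mathring q(0)/\varepsilon=O(1/L).\tag{4.12}$$

On even functions, $\mathcal M:H^{s+1}\to H^{s-1}$ is the sum of the multiplier $\langle n\rangle^2$, a compact operator, and an operator of norm at most $2/(s-1)$. So it is Fredholm of index zero. By nondegeneracy it is invertible. Define
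$$\mathcal F(v,\xi,\kappa)=\big(v-\mathcal M^{-1}\mathcal G,\ \ \xi+\mathcal L_\delta^{-1}\mathcal C,\ \ \kappa+\mathring q(0)/\varepsilon\big).$$

By Lemma 3.3 and (4.10), the second component has size at most $(C_0\Lambda/s+C)\varepsilon$ in the norm defining $\mathcal K$. Fix $s$ so large that Proposition 4.1 applies and $C_0/s\le\frac12$ in this bound. Then fix $\Lambda\ge2C$. By (4.11) and (4.12), $\mathcal F(\mathcal K)\subset\mathcal K$ for every small $d$ and all sufficiently small $\varepsilon$.

The set $\mathcal K$ is compact in $H^s\times H^s\times\mathbb R$, and $\mathcal F$ is continuous on it. Indeed, along a convergent sequence in $\mathcal K$ the solutions of (4.4) converge in the energy space, so the fluxes $Q$ converge as distributions on $S^2$. By the bounds above, $\mathcal G$ and $\mathcal C$ converge weakly in $H^{s-1}$ and $H^s$. The images therefore converge weakly in $H^{s+1}$, and strongly in $H^s$.

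Schauder's theorem gives a fixed point. It satisfies (2.4), with $\sigma_0$ in place of $\sigma$. Since $d$ can be arbitrarily small, the fixed points can be chosen so that
$$v\to v_*\ \text{ in }H^{s+1},\qquad\kappa=O(1/L).$$
From now on constants may depend on $\Lambda$.

### 4.4. The fixed point is a static extension

The function $z+i\rho=\cosh(t+i\theta)+O(e^{-t})$ is holomorphic in $e^{t+i\theta}$ outside the unit disc, with a simple pole at infinity. Since $R>0$ and $R_t>0$, its derivative does not vanish. For the same reason it maps the unit circle to a positively oriented Jordan curve. By the argument principle it is univalent. Thus $(\rho,z,\varphi)$ identifies $[0,\infty)\times S^2$ with the closed exterior of an embedded sphere of revolution in $\mathbb R^3$.

The harmonic function $U$ tends to $U_\infty=\log2+\varepsilon L\kappa$, so
$$U=U_\infty-m_0/|x|+O(|x|^{-2})$$
for a constant $m_0$. The function $k$ of (2.3) is constant on each half-axis and satisfies $|dk|=O(|x|^{-3})$. It can therefore be normalized to vanish on both half-axes, and then $k=O(|x|^{-2})$. So $(g,e^{-U_\infty}u)$ is a regular asymptotically flat static vacuum solution, of mass $m=e^{-U_\infty}m_0$.

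The boundary and the boundary value of $U$ are at least $C^{4,\alpha}$. Hence (2.5) holds for the actual $\sigma$ and the actual mean curvature $H_g$. It also holds for $(\sigma_0,H)$. Therefore $\sigma'=\sigma_0'$ and $e^\sigma H_g=e^{\sigma_0}H$. At a pole, $\sigma=W_0$ because $k=0$, and $\sigma_0=W_0$ because $b=0$. Thus $\sigma=\sigma_0$ and $H_g=H$, and the Bartnik data are (1.1).

It remains to prove smoothness up to the boundary. We use the coordinate $\vartheta$, in which $f$, $\gamma$ and $H$ are smooth. Recall that a radial function is $C^{\ell,\alpha}$ exactly when its even profile is.

Suppose that $u|_\Sigma$ and $z|_\Sigma$ are $C^{\ell,\alpha}$, with $\ell\ge4$. Since $\rho=uf$, the Euclidean boundary is $C^{\ell,\alpha}$. Schauder estimates and (2.3) give $U,k\in C^{\ell,\alpha}$, so $p\in C^{\ell-1,\alpha}$. The second equation in (2.4) can be written as
$$(f^2P)_\vartheta=f\big(2f_\vartheta\,p+H(fu)_\vartheta\big)=:\vartheta\,\Theta(\vartheta),$$
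where $\Theta$ is even and $C^{\ell-1,\alpha}$. Hence
$$P=(\vartheta/f)^2\int_0^1\tau\,\Theta(\tau\vartheta)\,d\tau$$
is $C^{\ell-1,\alpha}$ for $|\vartheta|<\pi$, and by symmetry everywhere. The same equation now gives $(fP)_\vartheta\in C^{\ell-1,\alpha}$. Since $z_\vartheta=-P\sin\vartheta$, we get $z|_\Sigma\in C^{\ell+1,\alpha}$. The first equation in (2.4), with $q=P-p$, gives $u|_\Sigma\in C^{\ell+1,\alpha}$. By induction the solution is smooth.

## 5. Geometry of the extension

**Proof of Theorem 1(a).** On $\Sigma$ we have $u_0/\varepsilon\to v_*$, $q/u_0\to-b/v_*$, $p\to1$ and $H\to0$. Also $e^{U_\infty}\to2$. The static equation gives
$$u\,\mathrm{Ric}(e_\varphi,e_\varphi)=pq/u+e^{-2\sigma}u'f'/f\longrightarrow-b/v_*.$$
All three assertions follow. ∎

Equations (2.2) and (2.3) imply $\Delta_0k=-|\nabla U|^2$, and hence $\Delta_0(\sigma+\log f)=-|\nabla\log f|^2$. Put $j=\sigma+W$ and $\chi=j-2W_S$. Then
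$$\Delta_0\chi=-2\cot\theta\,\psi'-2\tanh\tfrac t2\,\psi_t-|\nabla\psi|^2.\tag{5.1}$$
At $t=0$ we have $\chi=\log J$ and $\chi_t=e^{\sigma_0}H$.

**Proof of Theorem 1(b).** The computation follows Brill's mass formula [Br]. Write $\chi=2\psi-2\varepsilon L\kappa+\zeta$, where
$$\zeta=\sigma-W=k+\log(|\nabla\rho|/R).$$
The function $\zeta$ vanishes on the axis, and $\zeta$ and $\nabla\zeta$ are $O(e^{-2t})$ at infinity. Let $\rho_S=\sinh t\sin\theta$, and let $\operatorname{div}_0$ be the flat divergence in $(t,\theta)$. Then (5.1) is equivalent to
$$\operatorname{div}_0(\rho_S\nabla\zeta-\zeta\nabla\rho_S+2\rho_S\nabla\psi)-2\sin\theta\,\psi_t+\rho_S|\nabla\psi|^2=0.$$
Since $U_t=1/\sinh t-\psi_t+O(e^{-2t})$, we have $\sinh t\,\psi_t\to1-m_0$ at infinity. Integration over $[0,\infty)\times[0,\pi]$ gives
$$m_0=1+\varepsilon L\kappa+\frac14\int_0^\pi\log J\,\sin\theta\,d\theta+\frac14\iint\rho_S|\nabla\psi|^2.$$

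The first integral is $O(\varepsilon^2)$, because $J-1=O(\varepsilon)$ and $\int_0^\pi(J-1)\sin\theta\,d\theta=0$. For the second, use $\psi=\varepsilon\beta G+w$, $E(w)=O(\varepsilon)$ and $\int\omega^{-2}\sinh t\,dt=L+O(1)$. It equals $\varepsilon^2L(\int_0^\pi b^2\sin\theta\,d\theta+o(1))$.

Finally $m=\frac12e^{-\varepsilon L\kappa}m_0$ and $\varepsilon L\kappa=O(\varepsilon)$. The terms linear in $\varepsilon L\kappa$ cancel, and (b) follows. ∎

**Proof of Theorem 1(c).** From $\psi=\varepsilon\beta G+w$, $E(w)=O(\varepsilon)$, (3.3) and $\omega\ge\varepsilon$, we obtain
$$\int_0^\infty\big(\|\psi\|_4+\tanh\tfrac t2\,\|\psi_t\|_2+\|\nabla\psi\|_2^2\big)dt\le C\varepsilon,\qquad\int_0^\infty\|\psi\|_4^2dt\le C\varepsilon^2.\tag{5.2}$$
So the right side of (5.1) is $O(\varepsilon)$ in $L_t^1H^2$. A bounded solution of $y_{tt}-n^2y=F$ on $[0,\infty)$ satisfies $|y_t|+n|y|\le2|y_t(0)|+2\int|F|$. Applying this to each Fourier coefficient of $\chi$ gives
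$$\sup_t\|\nabla\chi\|_2\le C\varepsilon,\qquad j_t\ge2\tanh\tfrac t2-C\varepsilon.\tag{5.3}$$

Now let $t/\varepsilon$ range over a fixed bounded interval. There $R=\varepsilon v_*+t+o(\varepsilon)$, and (4.9) gives $R\psi_t=-\varepsilon b+o(\varepsilon)$. Integrate (5.1) from $0$ to $t$. By (5.2) and (5.3), every term other than $\chi_{tt}$ and $\psi_t^2$ contributes $o(\varepsilon)$. Thus
$$j_t=t+\varepsilon h-\varepsilon b^2\Big(\frac1{v_*}-\frac1{v_*+t/\varepsilon}\Big)+o(\varepsilon).\tag{5.4}$$

For a smooth symmetric $V\ge v_*$, consider the graph $t=T(\theta):=\varepsilon(V-v_*)$. Its mean curvature $H_V$ satisfies
$$e^\sigma\sqrt{1+T'^2}\,H_V=j_t-T'(j'+\cot\theta)-\frac{T''}{1+T'^2}=j_t-\Delta T+O(\varepsilon^2).\tag{5.5}$$
By (5.4) and (1.2), the right side equals
$$\varepsilon\big(-\Delta V+V+b^2/V+o(1)\big),\tag{5.6}$$
uniformly for $V$ in bounded subsets of $C^2$.

Choose a constant $\bar v>\max v_*$ with $h>b^2(1/v_*-1/\bar v)$. For $V=(1-\tau)v_*+\tau\bar v$ with $0\le\tau\le1$,
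$$-\Delta V+V+b^2/V\ge(1-\tau)\big(h-b^2/v_*+b^2/\bar v\big)+\tau\bar v>0.$$
Continue this family by the constants $V\ge\bar v$. By (5.3) and (5.5), $H_V>0$ for all constants $V\ge V_0$, where $V_0$ is independent of $\varepsilon$. For $\bar v\le V\le V_0$, positivity follows from (5.6).

These graphs foliate $M$. Their unit normal is a locally Lipschitz vector field with positive divergence. By the divergence theorem, every other surface enclosing $\Sigma$ has larger area. A closed minimal surface would touch a leaf from the inside, which the maximum principle forbids. ∎

## 6. Proof of Theorem 2

**Proposition 6.1.** *For every $N$ there are a constant $h>0$ and a real-analytic symmetric function $b$, vanishing exactly at the poles, such that (1.2) has $N$ distinct nondegenerate positive symmetric solutions satisfying the hypothesis of Theorem 1(c).*

*Proof.* Solve the initial value problem
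$$v''+\cot\theta\,v'=v-h+b^2/v,\qquad v(0)=1+a,\quad v'(0)=0,$$
and put $\Phi(a)=v'(\pi/2)$. Zeros of $\Phi$ give symmetric solutions, and simple zeros give nondegenerate ones.

*Step 1: constant $b$.* Take $b=\lambda$ large and $h=1+\lambda^2$. With $x=v-1$ and $\tau=\lambda\theta$, the equation becomes
$$\ddot x+c(\tau)\dot x+\frac{x}{1+x}-\lambda^{-2}x=0,\qquad c(\tau)=\lambda^{-1}\cot(\tau/\lambda).$$
On $(0,\lambda\pi/2]$ the function $c$ is decreasing and $0\le c\le1/\tau$. The energy is therefore nonincreasing. Hence $|x|\le2a$ for $0<a\le a_0$, where $a_0\le1/10$ is small and independent of $\lambda$.

The small orbits of the undamped equation are periodic. Let $\alpha$ be the maximum of $x$ on an orbit, $\Omega(\alpha)$ its frequency, and $I\asymp\alpha^2$ the area it encloses in the $(x,\dot x)$ plane. Let $\phi$ be the phase, that is, $\Omega$ times the time elapsed since passing through $(\alpha,0)$. Then $\dot x$ changes sign exactly at $\phi\in\pi\mathbb Z$.

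As $\lambda\to\infty$ the restoring term tends to $x-x^2+x^3-\cdots$. By the anharmonic frequency formula [LL, §28],
$$\Omega(\alpha)=\Omega(0)+\Omega_2\alpha^2+O(\alpha^3),\qquad\Omega_2\to\tfrac38-\tfrac5{12}=-\tfrac1{24}.$$
So we may assume that $\Omega(\alpha)\le\Omega(0)-\alpha^2/48$ for $\alpha\le a_0$.

In these coordinates the damped equation is
$$\frac{d}{d\tau}\log I=c\,Z_1(\alpha,\phi),\qquad\dot\phi=\Omega(\alpha)+c\,Z_2(\alpha,\phi).$$
The damping vector field $-\dot x\,\partial_{\dot x}$ vanishes at the origin, so $Z_1$ and $Z_2$ are smooth up to $\alpha=0$, uniformly for large $\lambda$. This field has divergence $-1$, so the $\phi$-average of $Z_1$ is $-1$. It is invariant under $\dot x\mapsto-\dot x$, so $Z_2$ is odd in $\phi$ and has average zero.

If $Z$ has average zero, write $Z=\Omega\,\partial_\phi\Gamma$ with $\Gamma$ periodic. Along a solution, $Z=\dot\Gamma+O(c)$. Integration by parts gives $\int_1^\tau cZ=O(1)$, since $c$ is monotone and $c\le1/\tau$. Choose the branch $\phi(1)\in(0,\pi)$, which is possible because $\dot x(1)<0$ for small $a$. Then, uniformly in $a$ and $\lambda$,
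$$\alpha(\tau)^2\ge\frac{\alpha(1)^2}{C\tau},\qquad\phi(\lambda\pi/2)=\int_1^{\lambda\pi/2}\Omega(\alpha)\,d\tau+O(1).$$

As $a\to0$, the final phase is $\Omega(0)\lambda\pi/2+O(1)$. For $a=a_0$, the amplitude $\alpha(1)$ is bounded below independently of $\lambda$. The final phase is then at most $\Omega(0)\lambda\pi/2-C^{-1}\log\lambda+O(1)$. The final phase is continuous in $a$. So for large $\lambda$, the function $\Phi$ takes alternating signs at $N+1$ successive points of $(0,a_0)$. Fix such a $\lambda$.

*Step 2: vanishing at the poles.* Keep $h$, and replace $b$ by
$$b_1=\frac{\lambda\sin^2\theta}{\delta+\sin^2\theta}.$$
As $\delta\to0$, $b_1\to\lambda$ boundedly and almost everywhere. Apply Gronwall's inequality to
$$v'(\theta)=\frac1{\sin\theta}\int_0^\theta(v-h+b^2/v)\sin\theta_1\,d\theta_1.$$
It shows that $v$ and $\Phi$ converge to those of Step 1, uniformly for $a\in[0,a_0]$. Fix $\delta$ so small that the sign changes persist and $3/4<v<5/4$.

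*Step 3: nondegeneracy.* Take $b=(1+\mu\sin^{2\ell}\theta)\,b_1$, with a real parameter $\mu$. Let $y$ solve the linearized equation with $y(\pi/2)=1$ and $y'(\pi/2)=0$. It has at most a logarithmic singularity at $\theta=0$, uniformly in $a$. Green's identity gives
$$\partial_\mu\Phi|_{\mu=0}=2\int_0^{\pi/2}\frac{b_1^2\,y}{v}\,\sin^{2\ell+1}\theta\,d\theta.$$
For large $\ell$ the weight concentrates at $\pi/2$, so this is positive for all $a\in[0,a_0]$. By Sard's theorem, all zeros of $\Phi$ in $(0,a_0)$ are simple for almost every small $\mu$. There are at least $N$ of them.

For the corresponding solutions,
$$b^2\Big(\frac1v-\frac1{\max v}\Big)\le\frac8{15}(1+|\mu|)^2\lambda^2<h.\qquad∎$$

**Proof of Theorem 2.** Apply Theorem 1 to the solutions $v_1,\dots,v_N$ of Proposition 6.1. For small $\varepsilon$ this gives $N$ extensions of the same data $(\gamma_\varepsilon,\varepsilon h)$. Each is strictly outer-minimizing and contains no closed minimal surface. The data are real-analytic and converge smoothly to $(\gamma_0,0)$, so $K_{\gamma_\varepsilon}>0$.

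Suppose that the $i$-th and $l$-th extensions were isometric along a sequence $\varepsilon\to0$. The induced isometries of $\gamma_\varepsilon$ would subconverge to an isometry $F$ of $\gamma_0$. Comparing $|A|$ by Theorem 1(a) gives $(|b|/v_i)\circ F=|b|/v_l$. So $F$ preserves the pair of poles, and hence every symmetric function. Thus $v_i=v_l$ and $i=l$.

For the interior, write the hemisphere metric near its boundary as $d\tau^2+\cos^2\tau\,\gamma_0$, with $\tau\le0$. Add the tensor $\gamma_\varepsilon-\gamma_0+\tau H_\varepsilon\gamma_\varepsilon$, multiplied by a fixed cutoff equal to one near $\tau=0$. The new metric induces $(\gamma_\varepsilon,H_\varepsilon)$ and has positive sectional curvature for small $\varepsilon$.

Finally, Chau and Martens [CM] proved that data with $K_\gamma\ge0$ and constant $H>0$ have Bartnik mass at most $\sqrt{|\Sigma|/16\pi}$. Here this bound equals $\frac12$. By Theorem 1(b), each of our extensions has mass greater than $\frac12$. ∎

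## 7. Proof of Theorem 3

Let $(M,g,u)$ be any static extension of $(\gamma,H)$, with $u\to1$ and mass $m$. The expansion $u=1-m/|x|+\cdots$ gives $\int_\Sigma p=4\pi m$. Put $\delta=\sup|H|$. In this section constants depend only on $\gamma$, and norms are taken on $\Sigma$. By enlarging $C(\gamma)$, we may assume that $\delta$ is small.

*Step 1: boundary estimates.* Let $\mathring A$ be the trace-free part of $A$. Equations (2.1) become
$$-\Delta_\gamma u+\big(K-\tfrac14H^2+\tfrac12|\mathring A|^2\big)u=Hp,\qquad\operatorname{div}_\gamma(u\mathring A)=d\big(p+\tfrac12uH\big)-H\,du.$$
Multiplying the first equation by $u$ and integrating gives
$$\|u\|_{H^1}+\|u\mathring A\|_{L^2}\le C\delta\|p\|_{L^2}.$$
Fix $c_0>0$ such that $-\Delta_\gamma+K-c_0$ is still positive definite. Since $u>0$, we have $(-\Delta_\gamma+K-c_0)u\le\delta|p|$. The comparison principle and the embedding $H^2\subset L^\infty$ give $\sup_\Sigma u\le C\delta\|p\|_{L^2}$.

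Let $y$ be $p+\frac12uH$ minus its mean, and solve $\Delta_\gamma\phi=y$. Pairing the second equation with $d\phi$ gives
$$\|y\|_{L^2}^2=\int_\Sigma\big(\langle u\mathring A,\nabla^2\phi\rangle-H\langle du,d\phi\rangle\big)\le C\delta\|p\|_{L^2}\|y\|_{L^2}.$$
Thus $\|p-m\|_{L^2}\le C\delta\|p\|_{L^2}$. For small $\delta$ it follows that
$$\sup_\Sigma u+\|p-m\|_{L^2}\le C\delta|m|.\tag{7.1}$$

*Step 2: an upper bound for the mass.* Let $u_D=1-\mathfrak c/|x|+\cdots$ be the harmonic function that vanishes on $\Sigma$, so that $\mathfrak c$ is the capacity of $\Sigma$. For asymptotically flat metrics of nonnegative scalar curvature on $\mathbb R^3\setminus B$, Bray and Miao [BM] proved that
$$\mathfrak c\le\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1+\sqrt{\frac1{16\pi}\int_\Sigma H^2}\Big).$$
In our case this gives $\mathfrak c\le\frac12+\frac\delta4$.

Green's identity gives $4\pi m=\int_\Sigma(1-u)\,\partial_\nu u_D$, and $\partial_\nu u_D>0$. Hence $\mathfrak c(1-C\delta|m|)\le m\le\mathfrak c$. For small $\delta$ this forces
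$$0<2m\le1+\delta/2.\tag{7.2}$$

*Step 3: a lower bound for the mass.* Following Bunting and Masood-ul-Alam [BMA], put $g_+=(1+u)^4g$. This metric is scalar-flat and asymptotically flat, and has mass zero. Its boundary data are
$$\gamma_+=(1+u)^4\gamma,\qquad H_+=(1+u)^{-2}\Big(H+\frac{4p}{1+u}\Big).$$
By (7.1) and (7.2), $\|H_+-4m\|_{L^2}\le C\delta$.

Let $D$ and $D_+$ be the Dirac operators of $\gamma$ and $\gamma_+$. Both are invertible by Bär's theorem. For $\Psi=(1+u)^{-1}\Xi$, conformal covariance gives
$$\|\Psi\|_{L^2(\gamma_+)}=\|(1+u)\Xi\|_{L^2(\gamma)},\qquad\|D_+\Psi\|_{L^2(\gamma_+)}=\|(1+u)^{-1}D\Xi\|_{L^2(\gamma)}.$$
These identities compare the two spectra. Interpolating between them, and using the embedding $H^{1/2}\subset L^4$ on $(\Sigma,\gamma)$, also gives a uniform Sobolev inequality:
$$\lambda_D(\gamma_+)\ge(1-C\delta)\lambda_D(\gamma),\qquad\|\Psi\|_{L^4(\gamma_+)}^2\le C\int_\Sigma\langle|D_+|\Psi,\Psi\rangle\,dA_{\gamma_+}.\tag{7.3}$$

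We now use Herzlich's form of Witten's argument [He]; see [BC] for the boundary value theory. Suppose that the quadratic form
$$\mathcal B(\Psi)=\int_\Sigma\big(\langle|D_+|\Psi,\Psi\rangle-\tfrac12H_+|\Psi|^2\big)\,dA_{\gamma_+}$$
were positive definite. Impose the Atiyah–Patodi–Singer boundary condition on the Dirac operator $\mathcal D$ of $g_+$. This condition is elliptic, and it is self-adjoint because $D_+$ is invertible. For compactly supported spinors satisfying it, the Lichnerowicz formula reads
$$\int_M|\mathcal D\Psi|^2=\int_M|\nabla\Psi|^2+\mathcal B(\Psi).$$
The problem is therefore coercive. So there is a harmonic spinor that satisfies the boundary condition and is asymptotic to a constant unit spinor. Witten's identity for this spinor is
$$0=4\pi\,m(g_+)=\int_M|\nabla\Psi|^2+\mathcal B(\Psi).$$
Hence $\Psi$ is parallel and vanishes on $\Sigma$, which is impossible.

So $\mathcal B(\Psi)\le0$ for some $\Psi\ne0$. On the other hand, Hölder's inequality and (7.3) give
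$$\frac12\int_\Sigma H_+|\Psi|^2\le\Big(\frac{2m}{\lambda_D(\gamma_+)}+C\delta\Big)\int_\Sigma\langle|D_+|\Psi,\Psi\rangle.$$
The factor in parentheses is therefore at least one. By (7.3) and (7.2),
$$\lambda_D(\gamma)\le2m+C\delta\le1+C\delta.\qquad∎$$
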